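\documentclass[a4paper,12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S^{n-1}}
\newcommand{\E}{\mathcal E}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Per}{Per}

\title{On the Hessian rearrangement of functions\\ and the sharp second order Sobolev inequality in $L^1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We find the best constant in the embedding of functions with bounded Hessian into $L^{n/(n-2)}(\R^n)$, $n\ge3$, when the Hessian is measured in the nuclear norm. The only extremals are the round cones. The proof uses a needle decomposition, and has analogies with the gradient rearrangement of Amato, Gentile, Nitsch and Trombetti. It also gives an $L^q$ comparison between a function of arbitrary sign supported in a bounded set and a cone over the ball of the same measure.

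We deduce a Saint-Venant type inequality for clamped plastic plates, and the dimensional asymptotics of the best constant for the Euclidean norm of the Hessian.
\end{abstract}

\section{Introduction}

Let $n\ge2$, and let $BH(\R^n)$ be the space of locally integrable functions whose distributional Hessian is a finite measure. We measure a symmetric matrix $A$ by its nuclear norm $|A|_1$, the sum of the absolute values of its eigenvalues, and we write
\[
\E(u)=|D^2u|_1(\R^n)
\]
for the resulting \emph{Hessian--Schatten total variation}. Throughout, $\Omega$ is a bounded open set with $|\partial\Omega|=0$, $\Omega^\sharp=B_R$ is the centered ball of the same measure, and
\[
BH_0(\Omega)=\{u\in BH(\R^n):\ u=0\text{ a.e. in }\R^n\setminus\Omega\}.
\]

Our purpose is to determine, for $n\ge3$, the best constant and the extremal functions in
\begin{equation}\label{problem}
\|u\|_{L^{n/(n-2)}(\R^n)}\le C\,\E(u).
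\end{equation}

For first derivatives the corresponding question was answered in 1960 by Federer and Fleming \cite{FF} and by Maz'ya \cite{Ma}: the sharp inequality is the isoperimetric inequality. For second derivatives the embedding is classical \cite{De}, but Schwarz symmetrization does not preserve the space; see \cite{Ci} for a substitute that loses the constants. Sharp higher order constants are known for $\|\Delta u\|_{L^2}$ \cite{Li}, for weak type estimates in terms of $\|\Delta u\|_{L^1}$ \cite{CRT,FM}, and for the embedding of $W^{n,1}(\R^n)$ into $L^\infty$ \cite{Sh,SS}.

The functional $\E$ is the dissipation of a plastic plate with the square yield condition, and it is used as a regularizer in inverse problems \cite{AABU}. The work closest to ours is that of Ambrosio, Brena and Conti \cite{ABC}. They prove that cones are extreme points of the unit ball of $\E$, modulo affine functions. They also study the planar case, where the bound $4\pi\|u\|_{L^\infty}\le\E(u)$ for compactly supported $u$ comes from averaging over rotations. Averaging decreases the left-hand side of \eqref{problem}, so it gives no information there. To our knowledge, the best constant in \eqref{problem} was not known for any $n\ge3$ and any choice of the matrix norm.

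The statement of our comparison theorem is modelled on the following result, which extends to BV a comparison theorem of Giarrusso and Nunziante \cite{GN}.

\begin{theorem}[{\cite[Theorem 1.2]{AGNT}}]\label{source}
Let $\Omega$ have finite perimeter, and let $u\in BV(\R^n)$ be non-negative and vanish outside $\Omega$. Let $\tilde u$ be the radially decreasing function on $\Omega^\sharp$ such that $|\nabla\tilde u|$ is the increasing rearrangement of $|\nabla^au|$ and $\tilde u=|D^su|(\R^n)/\Per(\Omega^\sharp)$ on $\partial\Omega^\sharp$. Then $\|u\|_{L^1}\le\|\tilde u\|_{L^1}$.
\end{theorem}

The idea is to rearrange the derivative instead of the function. One turns the derivative into a measure on a half-line, with an absolutely continuous part and a singular part. Integrating this measure against the reciprocal of the perimeter gives a majorant of the function. Finally one moves the mass outwards, which can only increase the norm, so that the singular part ends up on $\partial\Omega^\sharp$.

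Our proof has three similar steps, for the BV vector field $\nabla|u|$. All the mass will go to the boundary, so for $u\in BH_0(\Omega)$ we define $u^\star$ as the radially decreasing solution of
\begin{equation}\label{star}
\begin{cases}
|\nabla u^\star|=\dfrac{\E(u)}{2\Per(\Omega^\sharp)}&\text{in }\Omega^\sharp,\\[2mm]
u^\star=0&\text{in }\R^n\setminus\Omega^\sharp.
\end{cases}
\end{equation}
This is a \emph{cone}, by which we mean a function $c\,(b-|x-x_0|)_+$ with $c\in\R$, $b>0$, $x_0\in\R^n$. It satisfies $\E(u^\star)=\E(u)$. Let $\omega_n=|B_1|$ and
\[
c_q=\int_0^1x^q(1-x)^{n-1}\,dx .
\]
The main results are the following.

\begin{theorem}\label{main}
Let $n\ge3$ and $q=\frac n{n-2}$. Every $u\in BH(\R^n)\cap L^q(\R^n)$ satisfies
\[
\|u\|_{L^q(\R^n)}\le S_n\,\E(u),\qquad S_n=\tfrac12\,(n\omega_n)^{-\frac2n}\,c_q^{\frac{n-2}n}.
\]
Equality holds if and only if $u$ is a cone.
\end{theorem}

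\begin{theorem}\label{comparison}
Let $n\ge2$, and let $1\le q<\infty$ satisfy $(n-2)q\le n$. Every $u\in BH_0(\Omega)$ satisfies
\[
\|u\|_{L^q(\Omega)}\le\|u^\star\|_{L^q(\Omega^\sharp)}.
\]
If $(n-2)q<n$ and $u\ne0$, equality holds if and only if $\Omega$ is a ball, up to a null set, and $u$ is a translate of $\pm u^\star$.
\end{theorem}

No sign is assumed. This matters because $\E(|u|)$ can be larger than $\E(u)$: the gradient of $|u|$ jumps across the nodal set. Slicing along level sets, as in \cite{AGNT}, charges this jump to both adjacent nodal domains and loses a factor up to $2$. We slice instead along a family of disjoint half-lines. Each zero then serves only the nodal interval that precedes it, and half of the jump is enough.

The half-lines come from an optimal transport onto the sphere. This is a form of the needle decomposition of Klartag \cite{Kl}; needles going to infinity were used for the isoperimetric inequality by Cavalletti and Manini \cite{CM}. For transport proofs of first order Sobolev inequalities see \cite{CNV}.

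We draw three consequences:
\begin{itemize}
\item the ball uniquely minimizes the collapse load of a clamped plastic plate of given measure;
\item for the Euclidean norm of the Hessian, the best constant in \eqref{problem} is $2S_n$ up to a factor $1+(n-1)^{-1/2}$ (we do not determine its exact value);
\item for non-negative functions in the plane, the comparison holds pointwise and for the gradients.
\end{itemize}

Section \ref{prelim} collects the tools. Theorems \ref{main} and \ref{comparison} are proved together in Section \ref{proofs}, and Section \ref{appl} contains the consequences.

\section{Notations and preliminaries}\label{prelim}

\subsection{Functions of bounded Hessian}

We write $A=A_+-A_-$ for the splitting of a symmetric matrix into its positive and negative parts, so that
\begin{equation}\label{nuclear}
|A|_1=\tr A_++\tr A_-=2\tr A_+-\tr A .
\end{equation}
The exponent $q$ is always as in Theorem \ref{comparison}, and we set
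\[
\gamma=\frac nq-n+2\ge0 .
\]
Functions in $BH(\R^n)$ belong to $W^{1,1}_{\rm loc}\cap L^q_{\rm loc}$; see \cite{De,AABU}.

If $u(x)=\varphi(|x|)$, the Hessian away from the origin has the radial eigenvalue $\varphi''$, and the eigenvalue $\varphi'/r$ with multiplicity $n-1$. Hence
\begin{equation}\label{radial}
\E(u)\ge n\omega_n\Bigl(\int_{(0,\infty)}r^{n-1}\,d|D\varphi'|+(n-1)\int_0^\infty|\varphi'|\,r^{n-2}\,dr\Bigr).
\end{equation}
The Hessian of the cone $(b-|x|)_+$ has no mass at the origin. For this cone equality holds in \eqref{radial}, and both terms in the bracket equal $b^{n-1}$. Its $L^q$ norm is $(n\omega_nc_q)^{1/q}b^{1+n/q}$. So cones give equality in Theorem \ref{main}, and both theorems assert that
\begin{equation}\label{goal}
\|u\|_{L^q}\le\frac{(n\omega_nc_q)^{1/q}}{2n\omega_n}\,R^\gamma\,\E(u).
\end{equation}
When $\gamma=0$, every factor of the form $(\cdot)^\gamma$ is read as $1$.

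\begin{lemma}\label{approx}
Let $u$ be as in Theorem \ref{main} or Theorem \ref{comparison}. There are $u_k\in C_c^\infty(\R^n)$ with $u_k\to u$ in $W^{1,1}_{\rm loc}$ and $\limsup_k\E(u_k)\le\E(u)$. If $u\in BH_0(\Omega)$, we can take $u_k$ supported in the closed $1/k$-neighborhood $\Omega_k$ of $\Omega$, and $u_k\ge0$ if $u\ge0$.
\end{lemma}

\begin{proof}
Mollification does not increase $\E$, which settles the case of compact support. Otherwise, multiply first by $\zeta(x/k)$, where $\zeta\in C_c^\infty(B_2)$, $0\le\zeta\le1$, and $\zeta=1$ on $B_1$. With $U_k=B_{2k}\setminus \overline{B_k}$, this increases $\E$ by at most a constant times
\[
\int_{U_k}\Bigl(\frac{|u|}{k^2}+\frac{|\nabla u|}k\Bigr)dx\le C\Bigl(\|u\|_{L^{n/(n-2)}(U_k)}+|D^2u|_1(U_k)\Bigr)\longrightarrow0 .
\]
Here we used H\"older's inequality and the usual interpolation inequality on an annulus, rescaled.
\end{proof}

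\subsection{Systems of rays}

We write $d\theta$ for the surface measure on $\Sp$.

\begin{definition}
A \textbf{system of rays} consists of a Borel set $\Sigma\subset\Sp$ of full measure and Borel maps $\theta\mapsto x_\theta\in\R^n$ and $\theta\mapsto\rho_i(\theta)\ge0$, $i=1,\dots,n-1$, defined on $\Sigma$. Setting
\[
X_\theta(s)=x_\theta+s\theta,\qquad J_\theta(s)=\prod_{i=1}^{n-1}\bigl(s+\rho_i(\theta)\bigr),
\]
we require that, for every Borel function $g\ge0$,
\begin{equation}\label{rays}
\int_\Sigma\int_0^\infty g(X_\theta(s))\,J_\theta(s)\,ds\,d\theta\le\int_{\R^n}g\,dx .
\end{equation}
\end{definition}

Polar coordinates are the model case. We drop the index $\theta$ when it is fixed. The weight $J$ plays the role of the perimeter, and it satisfies an isoperimetric inequality.

\begin{lemma}\label{iso}
Let $\kappa(t)=J(t)^{-1}\bigl(n\int_0^tJ\,ds\bigr)^{\frac{n-1}n}$. Then $\kappa\le1$. If some $\rho_i$ is positive, then $\sup_{(0,T]}\kappa<1$ for every $T<\infty$. Moreover, if $0\le a<t$ and $r^n=n\int_a^tJ\,ds$, then
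\begin{equation}\label{kernel}
\Bigl(\int_a^t(t-s)^qJ(s)\,ds\Bigr)^{1/q}\le c_q^{1/q}\,r^{\gamma+n-1}\le c_q^{1/q}\,r^\gamma\,\kappa(t)J(t).
\end{equation}
\end{lemma}

\begin{proof}
By the inequality of arithmetic and geometric means,
\[
\frac{J'}J=\sum_i\frac1{s+\rho_i}\ge(n-1)J^{-\frac1{n-1}},\qquad\text{that is,}\qquad\bigl(J^{\frac n{n-1}}\bigr)'\ge nJ .
\]
Integration gives $\kappa\le1$. If some $\rho_i$ is positive, then either $J(0)>0$ or the $\rho_i$ are not all equal, and in both cases $\kappa<1$. Also $\kappa(t)^n\le(nt)^{n-1}/J(t)\to0$ as $t\to0$. This proves the second claim.

Let $W(s)=n\int_a^sJ$. Since $\kappa\le1$, we have $(W^{1/n})'\ge1$, so $W(s)^{1/n}\le r-(t-s)$ on $(a,t)$. Therefore
\[
\int_a^t(t-s)^qJ\,ds=\frac qn\int_a^t(t-s)^{q-1}W\,ds\le\frac qn\int_0^rx^{q-1}(r-x)^n\,dx=c_q\,r^{q+n}.
\]
Finally, $1+n/q=\gamma+n-1$ and $r^{n-1}\le\kappa(t)J(t)$.
\end{proof}

We need rays that share a given mass equally. We use the following theorem of McCann \cite{Mc}: \emph{if $\mu,\nu$ are Borel probability measures on $\R^n$ and $\mu$ is absolutely continuous, then $\nu$ is the image of $\mu$ under the gradient of a convex function.}

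\begin{lemma}\label{balanced}
Let $f\in L^1(\R^n)$ be non-negative and not a.e. zero. There are a system of rays and a convex $1$-Lipschitz function $w$ with the following properties.
\begin{enumerate}
\item[(i)] $\displaystyle\int_0^\infty f(X_\theta)J_\theta\,ds=\frac1{n\omega_n}\int_{\R^n}f\,dx$ for a.e. $\theta$.
\item[(ii)] Equality holds in \eqref{rays} if $g=0$ a.e. on $\{f=0\}$.
\item[(iii)] For $\theta\in\Sigma$, we have $\theta\in\partial w(x)$ if and only if $x=X_\theta(s)$ for some $s\ge0$. If $s>0$, then $\partial w(X_\theta(s))=\{\theta\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
By McCann's theorem, there is a convex function whose gradient $e$ sends $f\,dx$ to a multiple of $d\theta$. Let $G$ be a Borel set of full $f\,dx$-measure on which this function is differentiable and $|e|=1$. Let $w$ be the supremum of its tangent planes at the points of $G$. Then $w$ is convex and $1$-Lipschitz, and $e(x)\in\partial w(x)$ for $x\in G$.

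For $\theta\in\Sp$ consider the closed set $C(\theta)=\{x:\theta\in\partial w(x)\}$. If $x\in C(\theta)$ and $s>0$, then $w(x+s\theta)=w(x)+s$, so $x+s\theta\in C(\theta)$. Any $\eta\in\partial w(x+s\theta)$ satisfies $\eta\cdot\theta\ge1$ and $|\eta|\le1$, so $\eta=\theta$.

For $L\in\mathbb N$ let $S_L$ be the closed set of those $\theta$ for which $C(\theta)$ meets $\overline{B_L}$. The union of the $S_L$ contains $e(G)$, so it has full measure. The function
\[
h_L(\theta)=\max_{|x|\le L}\bigl(x\cdot\theta-w(x)\bigr)
\]
is semiconvex on $\Sp$, and on $S_L$ it coincides with the Legendre transform $w^*$. By Alexandrov's theorem it is twice differentiable almost everywhere. Let $\Sigma$ be a Borel set of full measure such that each $\theta\in\Sigma$ is, for some $L$, a density point of $S_L$ and a point of twice differentiability of $h_L$.

Let $\theta\in\Sigma$ and $x\in C(\theta)$. The function $\eta\mapsto w^*(\eta)-x\cdot\eta$ is minimal at $\theta$. Restricting it to $S_L$, and taking derivatives on the sphere, we get
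\[
x-(x\cdot\theta)\theta=\nabla h_L(\theta),\qquad\nabla^2h_L(\theta)+(x\cdot\theta)I\ge0 .
\]
Thus $C(\theta)$ is a half-line $x_\theta+[0,\infty)\theta$, which proves (iii). The map $\theta\mapsto x_\theta$ is Borel because the graph of $\partial w$ is closed. Let $\rho_i(\theta)\ge0$ be the eigenvalues of $\nabla^2h_L(\theta)+(x_\theta\cdot\theta)I$.

The set $\Sigma$ is a countable union of Borel sets on each of which the relevant $\nabla h_L$ is Lipschitz \cite[3.1.8]{Fe}. The map $(\theta,t)\mapsto\nabla h_L(\theta)+t\theta$ has Jacobian $\det(\nabla^2h_L+tI)$, which equals $J_\theta(s)$ at $t=x_\theta\cdot\theta+s$. By (iii), the open half-lines are disjoint. The area formula then shows that the endpoints $x_\theta$ form a null set, and that for every Borel set $A\subset\Sigma$
\[
\int_A\int_0^\infty g(X_\theta)J_\theta\,ds\,d\theta=\int_{\bigcup_{\theta\in A}C(\theta)}g\,dx .
\]
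This gives \eqref{rays}. By (iii), the domain of the last integral coincides with $\{x\in G:e(x)\in A\}$ up to an $f\,dx$-null set. Taking $A=\Sigma$ gives (ii). Taking $g=f$ and $A$ arbitrary gives (i).
\end{proof}

\section{Proof of Theorems \ref{main} and \ref{comparison}}\label{proofs}

Fix a system of rays and $u\in C_c^\infty(\R^n)$. For $\theta\in\Sigma$ and $s>0$ set
\[
\varphi(s)=u(X(s)),\qquad\tau(s)=\bigl|\nabla u-(\theta\cdot\nabla u)\theta\bigr|(X(s)).
\]
Let $Z=\{s>0:\varphi(s)\ne0\}$, and for $s\in Z$ let $z(s)$ be the first zero of $\varphi$ to the right of $s$. We define the measure $\sigma=\sigma^a+\sigma^s$ on $(0,\infty)$ by
\[
d\sigma^a=\tr\bigl(\sgn(u)D^2u\bigr)_+(X(t))\,J(t)\,dt,\qquad
\sigma^s=\sum_{\varphi(t)=0}|\nabla u(X(t))|\,J(t)\,\delta_t .
\]
The first term comes from the absolutely continuous part of $D\nabla|u|$. The second comes from half of its jump part.

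To handle the equality case we also use, for $0\le\eps\le1$, the measures
\[
d\sigma_\eps=(1+\eps^2)\,d\sigma+\eps^2|D^2u|_1(X(t))\,J(t)\,dt .
\]
Only $\eps=0$ is needed for the inequalities. The counterpart of the majorant of \cite{AGNT} is
\[
v_\eps(s)=\int_{(s,z(s)]}\frac{t-s}{J(t)}\,d\sigma_\eps(t),\qquad s\in Z .
\]

\begin{proposition}\label{majorant}
There is a measurable function $m_\eps$ on $\Sigma$ such that
\begin{equation}\label{mass}
\sigma_\eps\bigl((0,\infty)\bigr)\le m_\eps(\theta),\qquad\int_\Sigma m_\eps\,d\theta\le\Bigl(\frac12+2\eps^2\Bigr)\E(u).
\end{equation}
Moreover, for every $s\in Z$,
\begin{equation}\label{pointwise}
|\varphi(s)|+\eps\int_s^{z(s)}\tau\,dt\le v_\eps(s).
\end{equation}
\end{proposition}

\begin{proof}
Let $H_j(t)=t/\sqrt{t^2+j^{-2}}$ and
\[
g_j=\tr\bigl(H_j(u)D^2u\bigr)_++\tfrac12H_j'(u)|\nabla u|^2 .
\]
By \eqref{nuclear} and an integration by parts,
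\[
\E(u)\ge\int|H_j(u)D^2u|_1\,dx=2\int\tr\bigl(H_j(u)D^2u\bigr)_+dx-\int H_j(u)\Delta u\,dx=2\int g_j\,dx .
\]
Set $m_0(\theta)=\liminf_j\int_0^\infty g_j(X)J\,ds$. By \eqref{rays} and Fatou's lemma, $\int m_0\,d\theta\le\E(u)/2$.

We claim that $\sigma((0,\infty))\le m_0(\theta)$, and we may assume $m_0(\theta)<\infty$. The contribution of the first term of $g_j$ increases to $\sigma^a((0,\infty))$. For the second term, let $t$ be a zero of $\varphi$ with $\nabla u(X(t))\ne0$.

If $\varphi'(t)=0$, then $|\varphi|\le1/j$ on an interval of length of order $j^{-1/2}$ around $t$, and there $H_j'(\varphi)\ge j/3$. This would give $m_0(\theta)=\infty$. So the zero is simple, and in a neighborhood of it $\frac12H_j'(\varphi)|\varphi'|\,ds$ converges weakly to $\delta_t$. Since $|\nabla u|^2\ge|\nabla u||\varphi'|$, any such neighborhood contributes at least $|\nabla u(X(t))|J(t)$ in the limit. Summing over finitely many zeros proves the claim. Now \eqref{mass} holds with
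\[
m_\eps=(1+\eps^2)m_0+\eps^2\int_0^\infty|D^2u|_1(X)J\,ds .
\]

To prove \eqref{pointwise}, let $s\in Z$, $z=z(s)$, and $A=\sgn(\varphi(s))D^2u$. Choose a unit vector $\eta\perp\theta$ such that $\xi=\theta+\eps\eta$ satisfies
\[
-\sgn(\varphi(s))\,\xi\cdot\nabla u(X(s))=-|\varphi|'(s)+\eps\tau(s).
\]
The symmetric part of $\theta\otimes\xi$ has eigenvalues $\frac12(1\pm\sqrt{1+\eps^2})$ and possibly $0$. They all lie in $[-\eps^2,1+\eps^2]$, so $A\theta\cdot\xi\le\tr A_++\eps^2|A|_1$. Also $|\xi|\le1+\eps^2$. Integrating the derivative of $\xi\cdot\nabla u$ along the ray from $s$ to $z$, we obtain
\[
-|\varphi|'(s)+\eps\tau(s)\le|\xi|\,|\nabla u(X(z))|+\int_s^zA(X(t))\theta\cdot\xi\,dt\le\int_{(s,z]}\frac{d\sigma_\eps(t)}{J(t)} .
\]
The same bound holds at every point of $(s,z)$, with the same $z$. A second integration, with $\varphi(z)=0$, gives \eqref{pointwise}.
\end{proof}

We can now move the mass outwards.

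\begin{proof}[Proof of the inequalities]
Let $u\ne0$. If $\gamma=0$, Theorem \ref{comparison} is contained in Theorem \ref{main}. So there are two cases: $\gamma=0$ and $u$ is as in Theorem \ref{main}, or $\gamma>0$ and $u\in BH_0(\Omega)$.

Take the rays given by Lemma \ref{balanced} for $f=|u|^q$, and the functions $u_k$ of Lemma \ref{approx}. An index $k$ marks the objects built from $u_k$, while $\varphi,\tau,Z,z$ refer to $u$; the value $z(s)=\infty$ is allowed. By \eqref{rays}, after passing to a subsequence, for a.e. $\theta$ we have $\varphi_k\to\varphi$ in $W^{1,1}_{\rm loc}(0,\infty)$ and $\tau_k\to\tau$ in $L^1_{\rm loc}(0,\infty)$. In particular $\varphi$ has a locally absolutely continuous representative, $\varphi'=\theta\cdot\nabla u(X)$, and $\varphi_k\to\varphi$ locally uniformly.

When $\gamma>0$, define
\[
R_{\theta,k}^n=n\int_0^\infty\chi_{\Omega_k}(X)J\,ds,\qquad R_\theta^n=n\int_0^\infty\chi_{\overline\Omega}(X)J\,ds .
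\]
Then $R_{\theta,k}\to R_\theta>0$ for a.e. $\theta$. By \eqref{rays}, the mean value of $R_\theta^n$ over the sphere is at most $R^n$. Jensen's inequality gives
\begin{equation}\label{jensen}
\int_\Sigma R_\theta^{-\gamma}\,d\theta\ge n\omega_nR^{-\gamma}.
\end{equation}

For fixed $t$, the points $s\in Z_k$ with $t\in(s,z_k(s)]$ form an interval $(a,t)$ contained in $Z_k$, possibly empty. By Minkowski's integral inequality and \eqref{kernel},
\begin{equation}\label{minkowski}
\|v_{\eps,k}\|_{L^q(Z_k,J\,ds)}\le c_q^{1/q}R_{\theta,k}^\gamma\int\kappa\,d\sigma_{\eps,k}\le c_q^{1/q}R_{\theta,k}^\gamma\,m_{\eps,k}(\theta).
\end{equation}
Set
\[
N_\eps(\theta)=\Bigl\|\,|\varphi|+\eps\int_s^{z(s)}\tau\,dt\,\Bigr\|_{L^q(Z,J\,ds)},\qquad M_\eps(\theta)=\liminf_km_{\eps,k}(\theta).
\]
If $s\in Z$, then $s\in Z_k$ for large $k$ and $\liminf_kz_k(s)\ge z(s)$. So \eqref{pointwise}, \eqref{minkowski} and Fatou's lemma give
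\begin{equation}\label{oneray}
N_\eps(\theta)\le c_q^{1/q}R_\theta^\gamma M_\eps(\theta)\qquad\text{for a.e. }\theta .
\end{equation}
By \eqref{mass} and Fatou's lemma again,
\begin{equation}\label{allrays}
\int_\Sigma R_\theta^{-\gamma}N_\eps\,d\theta\le c_q^{1/q}\int_\Sigma M_\eps\,d\theta\le c_q^{1/q}\Bigl(\frac12+2\eps^2\Bigr)\E(u).
\end{equation}
By Lemma \ref{balanced}(i), $N_0=(n\omega_n)^{-1/q}\|u\|_{L^q}$ for a.e. $\theta$. Hence \eqref{allrays} with $\eps=0$ and \eqref{jensen} give \eqref{goal}.
\end{proof}

\begin{proof}[Proof of the equality cases]
Suppose that $u\ne0$ gives equality in \eqref{goal}. Then, for $\eps=0$, equality holds throughout \eqref{allrays}, and in \eqref{oneray} for a.e. $\theta$. We proceed in four steps.

\smallskip
\emph{Step 1. The gradient is parallel to the rays.} By H\"older's inequality, $N_\eps\ge N_0+\eps D$, where
\[
D(\theta)=N_0^{1-q}\int_Z|\varphi|^{q-1}\Bigl(\int_s^{z(s)}\tau\,dt\Bigr)J\,ds .
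\]
Then \eqref{allrays} gives $\eps\int R_\theta^{-\gamma}D\,d\theta\le2\eps^2c_q^{1/q}\E(u)$ for all $\eps\in(0,1]$. So $D=0$, and $\tau=0$ a.e. on $Z$, for a.e. $\theta$.

\smallskip
\emph{Step 2. For a.e. $\theta$, $J_\theta(s)=s^{n-1}$.} We show that \eqref{oneray} is strict for $\eps=0$ if some $\rho_i(\theta)$ is positive. If $\gamma>0$, all the measures $\sigma_{0,k}$ live on one bounded interval, and the claim follows from \eqref{minkowski} and Lemma \ref{iso}.

If $\gamma=0$, let
\[
K(t)=\int_0^t\frac{t-s}{J(t)}\,|\varphi(s)|^{q-1}J(s)\,ds .
\]
By \eqref{kernel}, $K(t)\le c_q^{1/q}\kappa(t)N_0^{q-1}$. The functions $s\mapsto(t-s)_+/J(t)$ are bounded in $L^q(J\,ds)$ and are at most $t^{2-n}$, so they tend weakly to $0$ as $t\to\infty$. Hence $K(t)\to0$, and Lemma \ref{iso} gives $\sup K<c_q^{1/q}N_0^{q-1}$. On the other hand, by \eqref{pointwise},
\[
N_0^q\le\liminf_k\int_0^\infty|\varphi_k||\varphi|^{q-1}J\,ds\le M_0(\theta)\,\sup K .
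\]
This proves the claim.

\smallskip
\emph{Step 3. The function $u$ is radial.} The function $w$ of Lemma \ref{balanced} tends to $+\infty$ at infinity, since its subgradients include a dense subset of $\Sp$. For $T\in\R$, the function
\[
\psi=\min\{|u|,1\}\,(T-w)_+
\]
is therefore in $W^{1,1}(\R^n)$, bounded and compactly supported. Both $\psi$ and $\nabla\psi$ vanish a.e. on $\{u=0\}$. By Step 1 and Lemma \ref{balanced}(iii), $\nabla\psi(X_\theta(s))=\psi_\theta'(s)\,\theta$ a.e., where $\psi_\theta=\psi\circ X_\theta$. Set
\[
\alpha(\theta)=-\int_0^\infty\psi_\theta'\,s^{n-1}ds=(n-1)\int_0^\infty\psi_\theta\,s^{n-2}ds\ge0 .
\]
Then $\alpha$ is integrable. The points $x_\theta$ are bounded on $\{\alpha>0\}$, because $w(x_\theta)<T$ there.

We write the identities $\int\nabla\psi\,dx=0$ and $\int(n\psi+x\cdot\nabla\psi)\,dx=0$ along the rays, using Lemma \ref{balanced}(ii) and Step 2. Since $\int_0^\infty(n\psi_\theta+s\psi_\theta')s^{n-1}ds=0$, they become
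\[
\int\alpha(\theta)\,\theta\,d\theta=0,\qquad\int\alpha(\theta)\,x_\theta\cdot\theta\,d\theta=0 .
\]
Consequently
\[
\iint\alpha(\theta)\alpha(\eta)\,(x_\theta-x_\eta)\cdot(\theta-\eta)\,d\theta\,d\eta=0 .
\]
The factor $(x_\theta-x_\eta)\cdot(\theta-\eta)$ is the sum of the non-negative quantity
\[
w(x_\eta)-w(x_\theta)-\theta\cdot(x_\eta-x_\theta)
\]
and of the one obtained by exchanging $\theta$ and $\eta$. So both vanish for a.e. pair with $\alpha(\theta)\alpha(\eta)>0$. This means that $\partial w(x_\eta)$ contains $\theta$ as well as $\eta$, and Lemma \ref{balanced}(iii) forces $x_\eta=x_\theta$.

As $T\to\infty$, the sets $\{\alpha>0\}$ increase to a set of full measure. Thus $x_\theta$ is a.e. constant, and we translate it to the origin. By Step 1, $\nabla u(x)$ is parallel to $x$ a.e., so $u(x)=\varphi(|x|)$.

\smallskip
\emph{Step 4. The function $u$ is a cone.} By \eqref{radial}, for a.e. $\lambda>0$ the set $\{|\varphi'|>\lambda\}$ is, up to a null set, a union of bounded intervals $(a_i,b_i)$ with disjoint closures. By the coarea formula,
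\[
\E(u)\ge n\omega_n\int_0^\infty\sum_i\bigl[(a_i^{n-1}+b_i^{n-1})+(b_i^{n-1}-a_i^{n-1})\bigr]d\lambda=2n\omega_n\int_0^\infty\sum_ib_i^{n-1}\,d\lambda .
\]
These intervals lie in the support $F$ of $\varphi$. Moreover $\varphi(r)\to0$ as $r\to\infty$, because $\varphi'$ is integrable at infinity and $u\in L^q$. Let $k_b(r)=b-r$ if $r<b$ and $(r,b)\subset F$, and $k_b(r)=0$ otherwise. For $r\in Z$,
\begin{equation}\label{layers}
|\varphi(r)|\le\int_r^{z(r)}|\varphi'|\,dt\le\int_0^\infty\sum_i\min\{k_{b_i}(r),\,b_i-a_i\}\,d\lambda .
\end{equation}

By \eqref{kernel}, $\|k_b\|_{L^q(r^{n-1}dr)}\le c_q^{1/q}R^\gamma b^{n-1}$. Equality requires $(0,b)\subset F$, and also $b=R$ if $\gamma>0$. Applying Minkowski's inequality to \eqref{layers} gives \eqref{goal} once more, so every step must be an equality.

It follows that, for a.e. $\lambda$ with $|\{|\varphi'|>\lambda\}|>0$, there is a single interval, of the form $(0,b)$. The radius $b$ does not depend on $\lambda$. For $\gamma>0$ it equals $R$. For $\gamma=0$ we have $q>1$, and equality in Minkowski's inequality makes the functions $k_b$ proportional. Equality in \eqref{layers} now gives $|\varphi|=c\,(b-r)_+$, so $u$ is a cone. If $\gamma>0$, its support is a ball of measure $|\Omega|$, which therefore agrees with $\Omega$ up to a null set. The converse implications were checked in Section \ref{prelim}.
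\end{proof}

\section{Three consequences}\label{appl}

\subsection{Collapse of a clamped plate}

Consider
\[
\Lambda(\Omega)=\inf\Bigl\{\E(u):\ u\in BH_0(\Omega),\ \int_\Omega u\,dx=1\Bigr\}.
\]
For $n=2$ this is the uniform load at which a clamped rigid-plastic plate collapses, under the square yield condition with unit yield moment. The part of $\E(u)$ on $\partial\Omega$ accounts for the hinge along the edge. Planar isoperimetric bounds for collapse loads go back to Schumann \cite{Sc}.

\begin{corollary}
For every $n\ge2$,
\[
\Lambda(\Omega)\ge\Lambda(\Omega^\sharp)=\frac{2n(n+1)}{R^2},
\]
with equality only if $\Omega$ is a ball up to a null set.
\end{corollary}

\begin{proof}
The infimum is attained, by compactness in $L^1$ and lower semicontinuity of $\E$. Apply Theorem \ref{comparison} with $q=1$ to a minimizer, and note that $\int u^\star\,dx=R^2\,\E(u)/(2n(n+1))$.
\end{proof}

\subsection{Other norms of the Hessian}

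For $1\le p\le\infty$, let $|A|_p$ be the $\ell^p$ norm of the eigenvalues of $A$; the Euclidean norm is $|A|_2$. Let $C_{n,p}$ be the best constant in
\[
\|u\|_{L^{n/(n-2)}}\le C_{n,p}\int_{\R^n}|D^2u|_p\,dx,\qquad u\in C_c^\infty(\R^n).
\]

\begin{corollary}
For $n\ge3$,
\[
\frac{2S_n}{1+(n-1)^{\frac1p-1}}\le C_{n,p}\le2S_n .
\]
In particular, $C_{n,p}/(2S_n)\to1$ as $n\to\infty$, for every $p>1$.
\end{corollary}

\begin{proof}
The lower bound comes from mollified cones, since the total variation of the Hessian of $(1-|x|)_+$ in this norm is $n\omega_n\bigl(1+(n-1)^{1/p-1}\bigr)$.

For the upper bound, let $q=n/(n-2)$ and take the rays of Lemma \ref{balanced} for $f=|u|^q$. Taylor's formula gives $|\varphi(s)|\le\int_s^\infty(t-s)|\varphi''(t)|\,dt$, and $|\varphi''|\le|D^2u|_p(X)$. By Minkowski's inequality and \eqref{kernel} with $\gamma=0$,
\[
(n\omega_n)^{-1/q}\|u\|_{L^q}\le c_q^{1/q}\int_0^\infty|D^2u|_p(X)\,J\,dt\qquad\text{for a.e. }\theta .
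\]
Integrate in $\theta$ and use \eqref{rays}.
\end{proof}

\subsection{Non-negative functions in the plane}

Here we can slice along level sets, exactly as in \cite{AGNT}, and the comparison becomes stronger. Let $u^\sharp$ denote the Schwarz rearrangement of $u$.

\begin{proposition}
Let $n=2$, and let $u\in BH_0(\Omega)$ be non-negative. Then $u^\sharp\le u^\star$ in $\Omega^\sharp$, and
\[
\|\nabla u\|_{L^q(\Omega)}\le\|\nabla u^\star\|_{L^q(\Omega^\sharp)}\qquad\text{for }1\le q\le2 .
\]
\end{proposition}

\begin{proof}
By Lemma \ref{approx} and lower semicontinuity, we may assume that $u$ is smooth and supported in a compact set of measure $V$, and prove the estimates with $V$ in place of $|\Omega|$. Write $\E=\E(u)$, $\mu(t)=|\{u>t\}|$ and $\Phi(t)=\int_{\{u=t\}}|\nabla u|\,d\mathcal H^1$.

Since $\int\Delta u\,dx=0$, we have $\int\tr(D^2u)_-\,dx=\E/2$. On a regular level curve, the second derivative of $u$ in the tangent direction is $-|\nabla u|$ times the curvature. Each regular level in $(0,\max u)$ contains an outer curve of total curvature $2\pi$. By the coarea formula, $\int_{\{u\le t\}}\tr(D^2u)_-\,dx\ge2\pi t$ for $0<t<\max u$. Hence, for a.e. such $t$,
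\[
0<\Phi(t)=-\int_{\{u>t\}}\Delta u\,dx\le\int_{\{u>t\}}\tr(D^2u)_-\,dx\le\frac\E2-2\pi t .
\]
Integrating in $t$, we get
\[
\int|\nabla u|^2dx\le\frac{\E^2}{16\pi}=\int|\nabla u^\star|^2dx .
\]
The case $q<2$ follows from H\"older's inequality, because $|\nabla u^\star|$ is constant on $\Omega^\sharp$.

Finally, the isoperimetric and Cauchy--Schwarz inequalities give $4\pi\mu\le-\Phi\mu'$ a.e. Since $\log\mu$ is non-increasing, integration yields
\[
\mu(t)\le V\Bigl(1-\frac{4\pi t}{\E}\Bigr)_+^2 .
\]
For $V=|\Omega|$, the right-hand side is the distribution function of $u^\star$.
\end{proof}

\begin{thebibliography}{AGNT}

\bibitem[AABU]{AABU} L. Ambrosio, S. Aziznejad, C. Brena, M. Unser, \emph{Linear inverse problems with Hessian--Schatten total variation}, arXiv:2210.04077.

\bibitem[ABC]{ABC} L. Ambrosio, C. Brena, S. Conti, \emph{Functions with bounded Hessian--Schatten variation: density, variational and extremality properties}, arXiv:2302.12554.

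\bibitem[AGNT]{AGNT} V. Amato, A. Gentile, C. Nitsch, C. Trombetti, \emph{On the gradient rearrangement of functions}, arXiv preprint, February 2023.

\bibitem[Ci]{Ci} A. Cianchi, \emph{Symmetrization and second-order Sobolev inequalities}, Ann. Mat. Pura Appl. 183 (2004), 45--77.

\bibitem[CM]{CM} F. Cavalletti, D. Manini, \emph{Rigidities of isoperimetric inequality under nonnegative Ricci curvature}, arXiv preprint, 2022.

\bibitem[CNV]{CNV} D. Cordero-Erausquin, B. Nazaret, C. Villani, \emph{A mass-transportation approach to sharp Sobolev and Gagliardo--Nirenberg inequalities}, Adv. Math. 182 (2004), 307--332.

\bibitem[CRT]{CRT} D. Cassani, B. Ruf, C. Tarsi, \emph{Best constants in a borderline case of second-order Moser type inequalities}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 27 (2010), 73--93.

\bibitem[De]{De} F. Demengel, \emph{Fonctions \`a hessien born\'e}, Ann. Inst. Fourier 34 (1984), 155--190.

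\bibitem[Fe]{Fe} H. Federer, \emph{Geometric Measure Theory}, Springer, 1969.

\bibitem[FF]{FF} H. Federer, W. H. Fleming, \emph{Normal and integral currents}, Ann. of Math. 72 (1960), 458--520.

\bibitem[FM]{FM} L. Fontana, C. Morpurgo, \emph{Optimal limiting embeddings for $\Delta$-reduced Sobolev spaces in $L^1$}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 31 (2014), 217--230.

\bibitem[GN]{GN} E. Giarrusso, D. Nunziante, \emph{Symmetrization in a class of first-order Hamilton--Jacobi equations}, Nonlinear Anal. 8 (1984), 289--299.

\bibitem[Kl]{Kl} B. Klartag, \emph{Needle decompositions in Riemannian geometry}, Mem. Amer. Math. Soc. 249 (2017), no. 1180.

\bibitem[Li]{Li} E. H. Lieb, \emph{Sharp constants in the Hardy--Littlewood--Sobolev and related inequalities}, Ann. of Math. 118 (1983), 349--374.

\bibitem[Ma]{Ma} V. G. Maz'ya, \emph{Classes of domains and imbedding theorems for function spaces}, Soviet Math. Dokl. 1 (1960), 882--885.

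\bibitem[Mc]{Mc} R. J. McCann, \emph{Existence and uniqueness of monotone measure-preserving maps}, Duke Math. J. 80 (1995), 309--323.

\bibitem[Sc]{Sc} W. Schumann, \emph{On isoperimetric inequalities in plasticity}, Quart. Appl. Math. 16 (1958), 309--314.

\bibitem[Sh]{Sh} I. Shafrir, \emph{The best constant in the embedding of $W^{N,1}(\R^N)$ into $L^\infty(\R^N)$}, Potential Anal. 50 (2019), 581--590.

\bibitem[SS]{SS} I. Shafrir, D. Spector, \emph{Best constants for two families of higher order critical Sobolev embeddings}, Nonlinear Anal. 177 (2018), 753--769.

\end{thebibliography}

\end{document}
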